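\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\Proof{\smallskip\noindent{\sc Proof: }}
\def\Proofof{\smallskip\noindent{\sc Proof }of }

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\Ql{\mathbb Q_\ell}
\def\A{\mathcal A}
\def\V{\mathcal V}
\def\KM{K^{\rm M}}
\def\Ho{\operatorname{H}}
\def\cl{\operatorname{cl}}
\def\res{\operatorname{res}}

\begin{document}

\title[Milnor symbols and Tate classes]{Milnor symbols and Tate classes of top degree for function fields over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Milnor $K$-theory; Beilinson--Tate conjecture; \'etale cohomology; dual complex.}
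\subjclass[2020]{19D45, 19F27, 14C35, 14F20, 14G15}

\begin{abstract}
Let $F$ be a finitely generated field of characteristic $p$ and transcendence degree $d$, and let $\ell\ne p$ be a prime. We prove that the $\ell$-adic Tate classes of $F$ of degree $d$ and twist $d$ are spanned by Milnor symbols. This settles the Beilinson--Tate conjecture at the generic point, in top degree, for all varieties over finite fields. The geometric statement behind it is that, over $\overline{\mathbb F}_p$, every top-dimensional rational cycle on the dual complex of a normal crossings divisor is the full system of residues of a sum of symbols. The symbols are obtained from an averaging argument over complete intersections all of whose points are rational over a large finite field.
\end{abstract}

\maketitle

\section{Setup and preparation}\label{setup}

Let $F$ be a finitely generated field of characteristic $p>0$ and of transcendence degree $d\ge1$ over $\F_p$. We fix a prime $\ell\ne p$ and an algebraic closure $k$ of $\F_p$, with Galois group $\Gamma$. The space of Tate classes of top degree of $F$ is
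$$T_\ell(F):=\varinjlim_U\ \Ho^d(U\times_{\F_p}k,\Ql(d))^\Gamma ,$$
where $U$ runs through the smooth integral $\F_p$-schemes of finite type with function field $F$. Cup products of Kummer classes define a map from Milnor $K$-theory,
$$\cl:\KM_d(F)\otimes\Ql\longrightarrow T_\ell(F).$$
The $\ell$-adic form of a conjecture of Beilinson \cite{Be}, which is due to Jannsen \cite{Ja1} and is often called the Beilinson--Tate conjecture, predicts that $\cl$ is onto. The same is predicted in degrees less than $d$, and on each $U$ with higher Chow groups in place of symbols. These statements belong to the circle of conjectures of Tate, Beilinson and Parshin over finite fields; see \cite{Ge}. For the Hodge-theoretic version at the generic point see \cite{dJL}.

If $E$ is finitely generated of transcendence degree $d$ over $\F_p$ or over $k$, we let $\V(E)$ be the set of valuations $\nu:E^\times\to\Z^d$ whose image has finite index. Here $\Z^d$ is ordered lexicographically. The rule
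$$\rho(\{f_1,\dots,f_d\})(\nu):=\det(\nu(f_1),\dots,\nu(f_d))$$
defines a linear map $\rho$ from $\KM_d(E)\otimes\Q$ to the space of $\Q$-valued functions on $\V(E)$. It records all $d$-fold iterated tame symbols. We denote its kernel by $N(E)$. Our main result is the following.

\begin{theorem}\label{main}
For all $F$ and $\ell$ as above, the following hold.
\begin{enumerate}
\item The map $\cl$ is surjective.
\item Its kernel is $N(F)\otimes\Ql$. Thus $(\KM_d(F)\otimes\Q)/N(F)$ is a $\Q$-structure on $T_\ell(F)$ which does not depend on $\ell$.
\item Suppose that $d\ge2$ and that $\cl(\alpha)$ comes from a Tate class on $U$. Then the tame symbol of $\alpha$ along any prime divisor $D$ of $U$ lies in $N(\F_p(D))\otimes\Ql$.
\end{enumerate}
\end{theorem}

The substance is in part (1). Conjecturally $N(F)=0$; we do not prove this, and we do not treat degrees less than $d$.

\begin{remark}\label{history}
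For $d=1$, the group $\Ho^1(U\times k,\Ql(1))$ is the $\ell$-adic realization of a Picard $1$-motive \cite{De1}. Part (1) then says that its Frobenius invariants are spanned by the units of $U$. This is Dirichlet's unit theorem for function fields, or equivalently the fact that the Jacobian of a curve has only torsion points over $k$.

For $d\ge2$ the published results known to us concern special varieties. Kahn \cite{Ka} treats varieties of abelian type which satisfy the Tate conjecture. Arapura and Kumar \cite{AK} treat semiabelian varieties and products of curves. Kondo and Yasuda \cite{KY} and P\'al \cite{Pa} construct elements with prescribed boundary from units on Drinfeld modular varieties. The norm residue isomorphism theorem expresses any class by symbols modulo $\ell^n$, but the symbols and their domain of definition change with $n$, so it does not give part (1).
\end{remark}

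We will deduce Theorem \ref{main} from a statement in which $\ell$ does not appear. By a \emph{pair} $(X,Z)$ we mean a smooth connected projective $k$-variety $X$ of dimension $d$, with a finite totally ordered family $Z=(Z_i)_{i\in B}$ of smooth divisors, such that each $Z_I=\bigcap_{i\in I}Z_i$ is empty or smooth of pure codimension $|I|$. The connected components of the $Z_I$, including $X=Z_\emptyset$, are the \emph{strata}. If $Y$ is a component of $Z_I$ and $I=\{i_1<\dots<i_{d-e}\}$, we write $I(Y)=I$, and we let $Y^{(r)}$ be the component of $Z_{I\setminus\{i_r\}}$ containing $Y$. A \emph{cycle} is a family of coefficients $n=(n_y)$, indexed by the strata of dimension $0$, such that
$$\sum_y n_y\sum_{r=1}^d(-1)^{r-1}y^{(r)}=0$$
as a formal sum of strata. In other words, it is a reduced $(d-1)$-cycle on the dual complex of $Z$.

Each $\nu\in\V(k(X))$ has residue field $k$, so its centre on $X$ is a closed point. For a divisor $D$ we let $\nu(D)$ be the value of a local equation of $D$ at that point. Given divisors $D_1,\dots,D_d$ and a closed point $y$, we define a function on $\V(k(X))$ by
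$$[D_1,\dots,D_d]_y(\nu):=\begin{cases}\det(\nu(D_1),\dots,\nu(D_d))&\text{if $\nu$ has centre $y$,}\\0&\text{otherwise.}\end{cases}$$
It is zero unless all $D_i$ pass through $y$. We put $[n]:=\sum_y n_y\,[(Z_i)_{i\in I(y)}]_y$.

\begin{theorem}\label{geometric}
Let $(X,Z)$ be a pair and $n$ a cycle with rational coefficients. Then there is an $\alpha\in\KM_d(k(X))\otimes\Q$ with $\rho(\alpha)=[n]$.
\end{theorem}

We prove this by duality. In Section \ref{relations}, a linear form which kills all symbols is turned into a cochain on the intersection points of strata with hypersurfaces. In Section \ref{averaging} we show that such a cochain is a coboundary, by proving that a certain quadratic form is positive definite. Taking a cochain of minimal norm and using a spectral gap is the method of Garland \cite{Ga}. Here the gap comes from the Lang--Weil estimate, in the manner of Tao's algebraic regularity lemma \cite{Ta}. Section \ref{enlarging} removes an auxiliary hypothesis, and Section \ref{link} passes to $\ell$-adic cohomology.

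\medskip

We end this section with some notation. Let $L$ be the fifth power of a very ample line bundle on $X$, and $W=\Ho^0(X,L)$. Taking products of linear forms, one sees that
\begin{equation}\label{jets}
W\longrightarrow\bigoplus_i L\otimes\mathcal O_X/\mathfrak m_{x_i}^{a_i}\quad\text{is onto if the $x_i$ are distinct and }\sum a_i\le6 .
\end{equation}
For a finite set $M$ of closed points, $W_M$ is the space of sections vanishing on $M$. The common zero scheme of a set $J$ of sections is $V(J)$. The degree of a stratum $Y$ of dimension $e$ is $D_Y=L^e\cdot Y$. If $u$ is a function of $m$-tuples, we put
$$(\delta u)(h_0,\dots,h_m)=\sum_{j=0}^m(-1)^j\,u(h_0,\dots,\widehat{h_j},\dots,h_m).$$
The case $m=0$, in which $u$ is a constant, is included.

\section{Local and global relations}\label{relations}

In Sections \ref{relations} and \ref{averaging} the pair $(X,Z)$ is subject to the following hypothesis.
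\begin{itemize}
\item[(S)] For every $I\subset B$ with $|I|\le d$, the classes of the $Z_j$ with $j\notin I$ span a subspace of $\operatorname{Pic}(X)\otimes\Q$ which contains the classes of all the $Z_i$.
\end{itemize}
Let $(\epsilon_i)$ be the standard basis of $\Q^B$, and let $P$ be the kernel of the map $\Q^B\to\operatorname{Pic}(X)\otimes\Q$ which sends $\epsilon_i$ to $Z_i$. For $\xi\in\bigwedge^{d-e}P$ and a stratum $Y$ of dimension $e$, we let $\xi_Y$ be the coefficient of $\bigwedge_{i\in I(Y)}\epsilon_i$ in $\xi$.

\begin{lemma}\label{xi}
(i) Let $Y$ be a stratum of dimension $e$ and $y\in Y$. There is a $\xi\in\bigwedge^{d-e}P$ with $\xi_Y=1$ and $\xi_{Y_1}=0$ for all other strata $Y_1$ of dimension $e$ through $y$.

(ii) There is a $\xi\in\bigwedge^{d-e}P$ with $\xi_Y\ne0$ for all strata $Y$ of dimension $e$.

(iii) For every $\xi\in\bigwedge^{d-e}P$ and every stratum $Y'$ of dimension $e+1$,
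$$\sum_{(Y,r):\ Y^{(r)}=Y'}(-1)^{r-1}\xi_YD_Y=0 .$$
\end{lemma}

\Proof At most $d$ of the $Z_j$ pass through $y$. By (S), for each $i\in I(Y)$ there is an element of $P$ which differs from $\epsilon_i$ by a combination of those $\epsilon_j$ with $y\notin Z_j$. The exterior product of these elements proves (i). A general linear combination of such products proves (ii).

For (iii), contract $\xi$ with the coordinate forms indexed by $I(Y')$. The result lies in $P$ and involves only divisors $Z_i$ with $i\notin I(Y')$. Its intersection number with $L^e\cdot Y'$ is zero, and up to sign this number is the sum in (iii). \ Q.E.D.

\begin{definition}
A finite set $J\subset W\setminus\{0\}$ is admissible if $Y\cap V(J')$ is smooth of pure dimension $\dim Y-|J'|$ for every stratum $Y$ and every $J'\subset J$ with $|J'|\le\dim Y$. An admissible tuple is an ordering of an admissible set.
\end{definition}

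The admissible sets form a simplicial complex $\A$. Those contained in $W_y$ form a subcomplex $\A_y$.

\begin{lemma}\label{bertini}
(i) Let $J$ be admissible and $|M|\le2$. Then $J\cup\{h\}$ is admissible for all $h$ in a dense open subset of $W_M$.

(ii) The reduced rational cohomology of $\A$, and of each $\A_y$, is zero.
\end{lemma}

\Proof Let $S=Y\cap V(J')$ with $J'\subset J$ and $|J'|<\dim Y$. By \eqref{jets}, the condition that $h|_S$ vanish to order two at $x$ has codimension $\dim S+1$ in $W_M$ if $x\in S\setminus M$, and codimension $\dim S\ge1$ if $x\in S\cap M$. This gives (i). Hence every finite subcomplex of $\A$ or $\A_y$ lies in a cone inside the same complex. So the reduced homology vanishes, and with it the cohomology. \ Q.E.D.

\medskip

A \emph{node} of dimension $e$ is a triple $(Y,J,y)$, where $Y$ is a stratum of dimension $e$, $J$ is an admissible $e$-tuple, and $y\in Y\cap V(J)$. Given $Y$ and $J$ there are exactly $D_Y$ choices for $y$. A \emph{cochain} is a $\Q$-valued function $c$ on nodes which is alternating in $J$. For $\xi\in\bigwedge^{d-e}P$ and an admissible $e$-tuple $J$, we put
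$$f_\xi(J):=\sum_{\dim Y=e}\xi_Y\sum_{y\in Y\cap V(J)}c(Y,J,y).$$

\begin{definition}
A cochain $c$ is closed if it satisfies the following two conditions.
\begin{itemize}
\item[(L)] If $\dim Y=e\ge0$, $J$ is an admissible $(e+1)$-tuple and $y\in Y\cap V(J)$, then
$$\sum_{r=1}^{d-e}(-1)^{r-1}c(Y^{(r)},J,y)+(-1)^{d-e}\,\bigl(\delta c(Y,\cdot\,,y)\bigr)(J)=0 .$$
\item[(G)] For $e\ge1$ and $\xi\in\bigwedge^{d-e}P$, we have $\delta f_\xi=0$ on admissible $(e+1)$-tuples.
\end{itemize}
\end{definition}

A \emph{potential} is a $\Q$-valued function $b(Y,K)$, where $Y$ is a stratum of positive dimension and $K$ is an admissible $(\dim Y-1)$-tuple, which is alternating in $K$. It defines a cochain by
$$(\Delta b)(Y,J,y):=\sum_{r=1}^{d-e}(-1)^{r-1}b(Y^{(r)},J)+(-1)^{d-e}\bigl(\delta b(Y,\cdot)\bigr)(J),$$
where $e=\dim Y$ and the last term is omitted if $e=0$.

\begin{lemma}\label{closed}
(i) The cochain $\Delta b$ is closed.

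(ii) Let $\varphi$ be a linear form on the space of $\Q$-valued functions on $\V(k(X))$ which vanishes on the image of $\rho$. Then the following cochain is closed:
$$c(Y,(h_1,\dots,h_e),y):=\varphi\bigl([(Z_i)_{i\in I(Y)},V(h_1),\dots,V(h_e)]_y\bigr).$$
\end{lemma}

\Proof (i) Condition (L) is the usual cancellation between the two orders of deleting two entries from a list. In $f_\xi$, the contributions of the terms $b(Y^{(r)},J)$ cancel by Lemma \ref{xi}(iii). What remains is $\pm\delta\bigl(\sum_Y\xi_YD_Y\,b(Y,\cdot)\bigr)$, and this is killed by $\delta$.

(ii) In the situation of (L), list the $Z_i$ with $i\in I(Y)$, followed by the $V(h)$ with $h\in J$, as $H_0,\dots,H_d$. By admissibility, the local equations of any $d$ of these divisors generate $\mathfrak m_y$. So if $\nu$ has centre $y$, at least two of the values $\nu(H_i)$ are equal to the minimum of $\nu$ on $\mathfrak m_y$. Therefore
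$$\sum_{i=0}^d(-1)^i[H_0,\dots,\widehat{H_i},\dots,H_d]_y(\nu)=\det\bigl(\nu(H_1)-\nu(H_0),\dots,\nu(H_d)-\nu(H_0)\bigr)=0 .$$
Applying $\varphi$ gives (L).

For (G), view $\xi$ as an exterior product of $\Q$-divisors, and let $(h_0,\dots,h_e)$ be admissible. The element
$$\xi\wedge(V(h_1)-V(h_0))\wedge\dots\wedge(V(h_e)-V(h_0))$$
is a rational combination of exterior products of principal divisors. So the determinant function which it defines on $\V(k(X))$ lies in the image of $\rho$. Expand the product, and split each term according to the finitely many possible centres. Then $\varphi$ takes the value $(\delta f_\xi)(h_0,\dots,h_e)$ on this function. \ Q.E.D.

\medskip

We want to prove that every closed cochain is of the form $\Delta b$. The essential step is the next proposition, whose proof occupies Section \ref{averaging}. For a given $e\ge1$, let $\Sigma$ be the union of the strata of dimension less than $e$. Note that
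\begin{equation}\label{finite}
\Sigma\cap V(K)\ \text{ is finite for every admissible $(e-1)$-tuple $K$.}
\end{equation}

\begin{proposition}\label{key}
Let $e\ge1$, and let $c$ be a closed cochain which vanishes on all nodes of dimension greater than $e$. Then for each stratum $Y$ of dimension $e$ there is an alternating function $b_Y$ on admissible $(e-1)$-tuples such that
$$c(Y,J,y)=(\delta b_Y)(J)\quad\text{for all nodes $(Y,J,y)$ with }y\notin\Sigma .$$
\end{proposition}

\begin{proposition}\label{exact}
Every closed cochain is of the form $\Delta b$.
\end{proposition}

\Proof We use descending induction on $e$. Suppose that $c$ is closed and vanishes in dimensions greater than $e$, where $e\ge1$. By (L), each $c(Y,\cdot\,,y)$ with $\dim Y=e$ is a cocycle on $\A_y$. Let $b$ be the potential which equals $(-1)^{d-e}b_Y$ on strata of dimension $e$ and is zero on the others. Replacing $c$ by $c-\Delta b$, we may assume that $c$ also vanishes on the nodes of dimension $e$ with $y\notin\Sigma$. We claim that it then vanishes on all nodes $(Y,J,y)$ of dimension $e$.

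Assume first that $\Sigma\cap V(J)=\{y\}$. Take $\xi$ as in Lemma \ref{xi}(i), so that $f_\xi(J)=c(Y,J,y)$. By \eqref{finite} and Lemma \ref{bertini}, we can find $h_0\in W$ such that $(h_0,J)$ is admissible and $V(h_0,K)$ misses $\Sigma$ for every $(e-1)$-element subset $K$ of $J$. Then $f_\xi(h_0,K)=0$ for all these $K$, and (G) gives $f_\xi(J)=0$.

If $y\in\Sigma$ and $J$ is arbitrary, choose $h_0\in W_y$ such that $(h_0,J)$ is admissible and $\Sigma\cap V(h_0,K)=\{y\}$ for all $K$ as above. The cocycle relation on $\A_y$ reduces us to the previous case. This proves the claim.

We may thus assume that $c$ vanishes in all positive dimensions. If $y$ is a stratum of dimension $0$, then (L), applied to one admissible section through $y$, shows that $c$ vanishes at $y$ as well. \ Q.E.D.

\medskip

\Proofof Theorem \ref{geometric} under hypothesis (S): Let $\varphi$ be any linear form which vanishes on the image of $\rho$. By Lemma \ref{closed}(ii) and Proposition \ref{exact}, its cochain is $\Delta b$ for some potential $b$. Since $n$ is a cycle,
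$$\varphi([n])=\sum_y n_y\sum_{r=1}^d(-1)^{r-1}b(y^{(r)},\emptyset)=0 .$$
As $\varphi$ was arbitrary, $[n]$ lies in the image of $\rho$. \ Q.E.D.

\section{Averaging}\label{averaging}

We now prove Proposition \ref{key}. We first set up a problem over a finite field and state two counting lemmas. We then solve the problem using these lemmas, and we prove them last.

Let $Y_1,\dots,Y_m$ be the strata of dimension $e$, with degrees $D_1,\dots,D_m$. We may assume $m\ge1$. Fix $\xi$ as in Lemma \ref{xi}(ii), and put $\xi_\alpha=\xi_{Y_\alpha}\ne0$. The sets $Y_\alpha^\circ=Y_\alpha\setminus\Sigma$ are disjoint; call their union $Y^\circ$. For $y\in Y_\alpha^\circ$ we write $\xi_y=\xi_\alpha$ and $c_y=c(Y_\alpha,\cdot\,,y)$.

If $K$ is an admissible $(e-1)$-tuple, the curves $Y_\alpha\cap V(K)$ are smooth of degree $D_\alpha$. They are connected, because an ample divisor on a smooth connected projective variety of dimension at least two is connected. They are distinct by \eqref{finite}.

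By (G) and Lemma \ref{bertini}(ii) we can write $f_\xi=\delta g$. Subtract $\delta g/(\xi_1D_1)$ from $c(Y_1,\cdot\,,y)$ for all $y\in Y_1$. This does not affect the statement to be proved, and afterwards $f_\xi=0$. Each $c_y$ is a cocycle on $\A_y$. So we can write $c_y=\delta a_y$, with $a_y$ an alternating function on the $(e-1)$-tuples of $\A_y$. We obtain
\begin{equation}\label{relation}
\sum_{y\in Y^\circ\cap V(J)}\xi_y\,(\delta a_y)(J)=0
\end{equation}
for every admissible $e$-tuple $J$ such that $V(J)$ misses $\Sigma$.

Proposition \ref{key} asserts that a system of linear equations over $\Q$ is solvable, and each equation involves finitely many unknowns. It is therefore enough to solve every finite subsystem. So we fix a finite field $\F_q\subset k$ over which $X$, $L$ and all strata are defined, and we consider only $\F_q$-rational points and sections. We may take $q$ as large as we wish. From now on $W$ and $W_M$ denote spaces of $\F_q$-rational sections, $\E$ denotes an average, and implied constants depend only on $X$, $Z$, $L$ and $\xi$.

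For $J\in W^e$ put $w(J)=\prod_\alpha D_\alpha!$ if $J$ is admissible, $V(J)$ misses $\Sigma$, and all geometric points of all the $Y_\alpha\cap V(J)$ are $\F_q$-rational. Otherwise put $w(J)=0$. For $M\subset Y^\circ(\F_q)$ with one or two elements, put
$$\kappa(M):=\prod_\alpha\frac{D_\alpha!}{(D_\alpha-|M\cap Y_\alpha|)!}.$$
Thus $\kappa(\{y\})=D_\alpha$ for $y\in Y_\alpha^\circ$. For distinct points $y\in Y_\alpha^\circ$ and $y'\in Y_\beta^\circ$, the number $\kappa(\{y,y'\})$ is $D_\alpha D_\beta$ if $\alpha\ne\beta$, and $D_\alpha^2-D_\alpha$ if $\alpha=\beta$.

\begin{lemma}\label{one}
If $K$ is an admissible $(e-1)$-tuple in $W_M$, then
$$\E_{h\in W_M}\,w(K,h)=\kappa(M)+O(q^{-1/2}).$$
\end{lemma}

\begin{lemma}\label{two}
Let $e\ge2$, and let $K'$ be an admissible $(e-2)$-tuple in $W_M$. For all functions $u,v:W_M\to\Q$,
$$\E_{h,h'\in W_M}\,w(K',h,h')u(h)v(h')=\kappa(M)\,\E u\,\E v+O\bigl(q^{-1/4}(\E u^2\,\E v^2)^{1/2}\bigr).$$
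\end{lemma}

\Proofof Proposition \ref{key}:

(1) Let $A$ be the finite-dimensional $\Q$-space of functions $a(K,y)=a_y(K)$, alternating in $K$, where $K$ is an admissible $(e-1)$-tuple and $y\in Y^\circ(\F_q)\cap V(K)$. We extend these functions by zero to $W^{e-1}\times Y^\circ(\F_q)$. We give $A$ the inner product with
$$\|a\|^2=q^{-1}\,\E_{K\in W^{e-1}}\sum_y a(K,y)^2 .$$
Let $A_1$ be the subspace of those $a$ for which each $a_y$ is $\delta$ of an alternating function on the rational $(e-2)$-tuples of $\A_y$; for $e=1$ put $A_1=0$. Let $A_2$ be the subspace of those $a$ which are given on each $Y_\alpha^\circ$ by $a(K,y)=b_\alpha(K)$, with alternating functions $b_\alpha$ satisfying $\sum_\alpha\xi_\alpha D_\alpha b_\alpha=0$.

The elements of $A_1+A_2$ satisfy \eqref{relation} whenever $w(J)\ne0$. It suffices to show that the function $a$ found above lies in $A_1+A_2$, since then $c_y=\delta b_\alpha$ for $y\in Y_\alpha^\circ(\F_q)$. After subtracting its orthogonal projection, we have to prove this: \emph{if $a$ is orthogonal to $A_1+A_2$ and satisfies \eqref{relation} whenever $w(J)\ne0$, then $a=0$.}

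(2) For $K\in W^{e-1}$ put
$$s_\alpha(K)=q^{-1}\sum_{y\in Y_\alpha^\circ}a(K,y),\qquad t_\alpha(K)=q^{-1}\sum_{y\in Y_\alpha^\circ}a(K,y)^2 .$$
Orthogonality to $A_2$ says that the vector $(s_\alpha(K))_\alpha$ is proportional to $(\xi_\alpha D_\alpha)_\alpha$. Hence
\begin{equation}\label{orth2}
\Bigl(\sum_\alpha\xi_\alpha D_\alpha s_\alpha\Bigr)^2=\Bigl(\sum_\alpha\xi_\alpha^2D_\alpha^2\Bigr)\Bigl(\sum_\alpha s_\alpha^2\Bigr)\ \ge\ \sum_\alpha\xi_\alpha^2D_\alpha s_\alpha^2 .
\end{equation}
For $e\ge2$, orthogonality to $A_1$ says that
\begin{equation}\label{orth1}
\E_{h\in W_y}\,a(K',h,y)=0\quad\text{for all $K'\in W^{e-2}$ and all $y$.}
\end{equation}
For $J\in W^e$, let $J_j$ be $J$ with its $j$-th entry deleted, and put
$$u_j(J)=\sum_{y\in Y^\circ(\F_q)\cap V(J)}\xi_y\,a(J_j,y).$$
By \eqref{relation}, $w\cdot(\sum_j(-1)^ju_j)^2$ is identically zero. We average over $J$, using that $w$ is symmetric and $a$ is alternating, and find
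\begin{equation}\label{garland}
\E\,wu_e^2\ \le\ (e-1)\,|\E\,wu_{e-1}u_e| .
\end{equation}
For $e=1$ the right side is to be read as zero.

(3) We bound the left side of \eqref{garland} from below. A random section lies in $W_M$ with probability $q^{-|M|}$. So, with $M=\{y,y'\}$, Lemma \ref{one} gives
$$\E\,wu_e^2=\E_K\sum_{y,y'}\xi_y\xi_{y'}\,a(K,y)a(K,y')\,q^{-|M|}\bigl(\kappa(M)+O(q^{-1/2})\bigr).$$
For each $K$, the function $a(K,\cdot)$ is supported on $O(q)$ points. Hence $(q^{-1}\sum_y|a(K,y)|)^2=O(\sum_\alpha t_\alpha)$. Separating the terms with $y=y'$ from the others, we obtain
$$\E\,wu_e^2=\E_K\Bigl[\sum_\alpha\xi_\alpha^2D_\alpha t_\alpha+\Bigl(\sum_\alpha\xi_\alpha D_\alpha s_\alpha\Bigr)^2-\sum_\alpha\xi_\alpha^2D_\alpha s_\alpha^2\Bigr]+O(q^{-1/2}\|a\|^2).$$
By \eqref{orth2}, it follows that
\begin{equation}\label{lower}
\E\,wu_e^2\ \ge\ \bigl(\min_\alpha\xi_\alpha^2D_\alpha-O(q^{-1/2})\bigr)\|a\|^2 .
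\end{equation}

(4) Let $e\ge2$. We bound the right side of \eqref{garland}. We have
$$\E\,wu_{e-1}u_e=\E_{K'}\sum_{y,y'}\xi_y\xi_{y'}\,q^{-2|M|}\,\E_{h,h'\in W_M}\,w(K',h,h')\,a(K',h,y)\,a(K',h',y'),$$
where $y,y'$ run through $Y^\circ(\F_q)\cap V(K')$. Fix an admissible $K'$ and put $\sigma(y)=\E_{h\in W_y}a(K',h,y)^2$. Note that
$$\|a\|^2=q^{-2}\,\E_{K'}\sum_y\sigma(y).$$
By \eqref{orth1} and Lemma \ref{two}, the terms with $y=y'$ contribute $O(q^{-2-1/4}\sum_y\sigma(y))$.

For $y\ne y'$ put
$$\mu(y,y')=\E_{h\in W_M}a(K',h,y),\qquad \sigma(y,y')=\E_{h\in W_M}a(K',h,y)^2 .$$
By Lemma \ref{two} and the inequality $2|xx'|\le x^2+x'^2$, these terms contribute
$$O\Bigl(q^{-4}\sum_{y\ne y'}\bigl(\mu(y,y')^2+q^{-1/4}\sigma(y,y')\bigr)\Bigr).$$
If $(K',h)$ is admissible, then $Y^\circ\cap V(K',h)$ has $O(q)$ rational points. Therefore $\sum_{y'}\sigma(y,y')=O(q^2\sigma(y))$.

Next consider the functions $\psi_{y'}(h)=\mathbf 1_{h(y')=0}-q^{-1}$ on $W_y$, for $y'\ne y$. By \eqref{jets} they are pairwise orthogonal, and $\E\psi_{y'}^2\le q^{-1}$. By \eqref{orth1},
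$$\mu(y,y')=q\,\E_{h\in W_y}\,a(K',h,y)\psi_{y'}(h).$$
So Bessel's inequality gives $\sum_{y'}\mu(y,y')^2\le q\,\sigma(y)$. Collecting the terms and averaging over $K'$, we find
\begin{equation}\label{upper}
\E\,wu_{e-1}u_e=O(q^{-1/4}\|a\|^2).
\end{equation}

For large $q$, the estimates \eqref{garland}, \eqref{lower} and \eqref{upper} force $a=0$. This proves the proposition, subject to the two lemmas. \ Q.E.D.

\medskip

Both lemmas rest on the following count. The monodromy argument in its proof is classical; see \cite{BH} for positive characteristic, and \cite{En} for closely related statistics over finite fields.

\begin{lemma}\label{split}
Let $C_1,\dots,C_r\subset X$ be distinct smooth geometrically connected projective curves over $\F_q$, with $r\le2m$ and $L\cdot C_i\le\max_\alpha D_\alpha$. Let $M\subset X(\F_q)$ have at most two elements, and put $n_i=L\cdot C_i-|M\cap C_i|$. Then the proportion of $h\in W_M$ whose zeros on every $C_i$ are simple and $\F_q$-rational is
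$$\prod_i\frac1{n_i!}+O(q^{-1/2}).$$
\end{lemma}

\Proof View $W_M$ as an affine space. Let $W^\circ$ be the open subset of sections with only simple zeros on each $C_i$; it is dense by the argument of Lemma \ref{bertini}. Ordering the $n_i$ zeros on $C_i\setminus M$, for each $i$, defines a finite \'etale cover $\widetilde W\to W^\circ$ with group $\prod_iS_{n_i}$. We claim that $\widetilde W$ is geometrically connected. Let $G\subset\prod_i S_{n_i}$ be the geometric monodromy group, and fix $i$. Note that $n_i\ge3$.

Consider the triples $(h,x,x')$ with $h\in W_M$ and $x\ne x'$ zeros of $h$ on $C_i\setminus M$. By \eqref{jets} they form a vector bundle over an irreducible variety. So the image of $G$ in $S_{n_i}$ is doubly transitive.

Now choose a geometric point $x\in C_i\setminus M$ on none of the other curves. Inside the space of $h\in W_M$ whose restriction to $C_i$ vanishes to order at least two at $x$, we use \eqref{jets} again. A triple zero at $x$ is a condition of codimension one. So is a double zero on some $C_j$ at a point of $M$. A double zero on $C_j$ at any other given point has codimension two. Hence there is an $h_0$ with a zero of order exactly two at $x$, all of whose other zeros on all the curves are simple.

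The variety of pairs $(h,x')$ with $h\in W_M$, $x'\in C_i\setminus M$ and $h(x')=0$ is smooth. So its strict henselization at $(h_0,x)$ is a domain, and it is free of rank two over the strict henselization of $W_M$ at $h_0$. All other sheets over $h_0$ are \'etale. Thus $G$ contains an element which is a transposition in $S_{n_i}$ and is trivial in the other factors. By double transitivity, its conjugates generate $S_{n_i}$. This proves the claim.

The varieties $\widetilde W$ have bounded degree in a space of bounded dimension. By Lang--Weil \cite{LW}, we have $|\widetilde W(\F_q)|=|W_M|(1+O(q^{-1/2}))$. Each section to be counted lies under exactly $\prod n_i!$ rational points of $\widetilde W$, and no other section lies under any. \ Q.E.D.

\medskip

\Proofof Lemma \ref{one}: By Lemma \ref{bertini} and \eqref{finite}, the $h\in W_M$ for which $(K,h)$ is not admissible, or $V(K,h)$ meets $\Sigma$, lie in a proper closed subset. These subsets vary in a constructible family with $K$ and $M$, so they contain a proportion $O(q^{-1})$ of the sections. Now apply Lemma \ref{split} to the curves $Y_\alpha\cap V(K)$. \ Q.E.D.

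\medskip

\Proofof Lemma \ref{two}: Put $R(h,h')=w(K',h,h')-\kappa(M)$ and
$$S(h,\tilde h)=\E_{h'\in W_M}R(h,h')R(\tilde h,h').$$
Both functions are bounded. For all but a proportion $O(q^{-1})$ of the pairs $(h,\tilde h)$, the tuples $(K',h)$ and $(K',\tilde h)$ are admissible, and the $2m$ curves $Y_\alpha\cap V(K',h)$ and $Y_\alpha\cap V(K',\tilde h)$ are distinct. For such a pair, apply Lemma \ref{split} to all $2m$ curves, discarding a proportion $O(q^{-1})$ of the $h'$ as in the previous proof. This gives
$$\E_{h'}\,w(K',h,h')\,w(K',\tilde h,h')=\kappa(M)^2+O(q^{-1/2}).$$
With Lemma \ref{one} we get $S(h,\tilde h)=O(q^{-1/2})$ for these pairs. Hence $\E S^2=O(q^{-1})$. Two applications of the Cauchy--Schwarz inequality now give
$$|\E\,R(h,h')u(h)v(h')|^2\le\E v^2\cdot\E\,u(h)u(\tilde h)S(h,\tilde h)\le\E v^2\,\E u^2\,(\E S^2)^{1/2},$$
which is the assertion. \ Q.E.D.

\section{Enlarging the boundary}\label{enlarging}

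We explain why hypothesis (S) is harmless. Given any pair $(X,Z)$, choose a very ample divisor $H$ such that all the $H+Z_i$ are very ample. Add to the family $Z$, one after another, $d+1$ general members of $|H|$ and $d+1$ general members of each $|H+Z_i|$. By Bertini's theorem we again have a pair. It satisfies (S), since after removing any $d$ divisors at least one member of each of these linear systems is left.

The old strata are still strata, with the same sets $I(Y)$. So a cycle $n$ for the old pair, extended by zero, is a cycle for the new pair, and $[n]$ is unchanged. Theorem \ref{geometric} is now proved in full.

\section{The link with Tate classes}\label{link}

We recall two standard facts. The first is de Jong's theorem \cite[Thm.~4.1]{dJ}. For an integral projective $k$-variety and a proper closed subset, there is a generically finite surjective morphism from a smooth projective variety, under which the preimage of the subset is a strict normal crossings divisor.

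The second concerns a pair $(X,Z)$ and the inclusion $j$ of $U=X\setminus\bigcup Z_i$; see for example \cite{Ja2}. The stalk of $R^bj_*\Ql(b)$ at a point $y$ is the $b$-th exterior power of the space which has as a basis the Kummer classes of local equations of the $Z_i$ through $y$. The Leray spectral sequence reads
$$E_2^{a,b}=\bigoplus_{|I|=b}\Ho^a(Z_I,\Ql(d-b))\ \Longrightarrow\ \Ho^{a+b}(U,\Ql(d)),$$
and $d_2:E_2^{0,d}\to E_2^{2,d-1}$ is, up to sign, the boundary map of the dual complex. So the edge map attaches to each $t\in\Ho^d(U,\Ql(d))$ a cycle $\res t$ with coefficients in $\Ql$. We extend $n\mapsto[n]$ and $\rho$ to such coefficients by linearity.

\begin{lemma}\label{residues}
(i) If $t$ is fixed by some power of Frobenius and $[\res t]=0$, then $t=0$.

(ii) If $\alpha$ is a $\Ql$-linear combination of symbols in units of $U$, then $[\res\cl(\alpha)]=\rho(\alpha)$.

(iii) Let $(X',Z')$ be a pair and $\pi:X'\to X$ a generically finite surjective morphism with $\pi(U')\subset U$. Then $[\res\pi^*t](\nu)=[\res t](\nu|_{k(X)})$ for all $\nu\in\V(k(X'))$.
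\end{lemma}

\Proof (i) For each stratum $y$ of dimension $0$, there is a valuation with centre $y$ which sends the local equations of the $Z_i$ to the standard basis of $\Z^d$. So $\res t=0$. By Deligne's theorem \cite{De2}, $E_2^{a,d-a}$ is pure of weight $-a$. Hence the kernel of the edge map has only negative weights, and $t=0$.

For (ii) and (iii), note that if $\nu$ has centre $y$, then $[\res t](\nu)$ is obtained by applying $\det\nu$ to the image of $t$ in the stalk at $y$. A unit of $U$ is, near $y$, a monomial in the local equations times a local unit. The local unit has value $0$ under $\nu$, and it has trivial Kummer class in the stalk. This gives (ii). The same remark, applied to the pullbacks of the local equations, gives (iii). \ Q.E.D.

\medskip

Call a pair $(X,Z)$ a \emph{model} of $F$ if $k(X)$ is given as a finite extension of a compositum $Fk$. By de Jong's theorem, finitely many given classes in $T_\ell(F)$ and elements of $F^\times$ become classes and units on $U$ for a suitable model. A class in $T_\ell(F)$ which becomes zero on a model is zero, by the trace map and the invariance of \'etale cohomology under purely inseparable extensions. For the same reason, $T_\ell(F)\to T_\ell(F')$ is injective for every finite extension $F'/F$. Valuations in $\V(k(X))$ restrict to valuations in $\V(F)$, and a positive multiple of any valuation in $\V(F)$ arises in this way.

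\medskip

\Proofof Theorem \ref{main}: We begin with (2). Let $\alpha\in\KM_d(F)\otimes\Ql$, and choose a model on which the entries of $\alpha$ are units. If $\rho(\alpha)=0$, then $\cl(\alpha)=0$ by Lemma \ref{residues}(i) and (ii). If $\cl(\alpha)=0$, we may choose the model so that the class is already zero on $U$, and then $\rho(\alpha)=0$ by Lemma \ref{residues}(ii).

For (1), let $t\in T_\ell(F)$, and choose a model on which $t$ is defined. The cycle $\res t$ is a $\Ql$-linear combination of rational cycles. By Theorem \ref{geometric}, there is an $\alpha\in\KM_d(k(X))\otimes\Ql$ with $\rho(\alpha)=[\res t]$. It is defined over a finite extension $F'\subset k(X)$ of $F$. Pass to a pair $(X',Z')$ over $(X,Z)$ on which the entries of $\alpha$ are units. Lemma \ref{residues} shows that $\cl(\alpha)-t$ is zero on $U'$. Hence $\cl(\alpha)=t$ in $T_\ell(F')$.

We may enlarge $F'$ and assume that it is normal over $F$. The restriction to $F'$ of the norm $N_{F'/F}\alpha$ is the inseparable degree times $\sum_{\sigma\in\operatorname{Aut}(F'/F)}\sigma\alpha$; see \cite[Ch.~7]{GS} for the norm and its base change formula. The class of this element is $[F':F]\,t$. Since $T_\ell(F)$ injects into $T_\ell(F')$, we get $t=\cl(N_{F'/F}\alpha)/[F':F]$.

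For (3), let $t$ be the given class on $U$. Choose a model $(X,Z)$ such that the complement of $\bigcup Z_i$ is proper over $U\times k$. Lemma \ref{residues}(ii) and (iii), applied on a sufficiently large pair over it, give $\rho(\alpha)=[\res t]$ on $\V(k(X))$. Let $\nu_0\in\V(\F_p(D))$, and let $\nu$ extend a multiple of the composite of $\operatorname{ord}_D$ with $\nu_0$. Up to a nonzero factor, the value of $\rho(\partial_D\alpha)$ at $\nu_0$ is $\rho(\alpha)(\nu)$. The first coordinate of $\nu$ is a valuation whose centre lies on no $Z_i$. So every $\nu(Z_i)$ has first coordinate zero, and $[\res t](\nu)=0$. \ Q.E.D.

\begin{remark}
The proof of Lemma \ref{closed} uses only symbols whose entries are ratios of sections of $L$, or functions with divisor supported on the enlarged boundary. Hence these symbols already suffice in Theorem \ref{geometric}. The degree of the auxiliary hypersurfaces is thus fixed in advance, and it is their field of definition which has to be large.
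\end{remark}

\section{Examples}

We close with two examples. The first shows that the symbols need not be visible on the open variety itself. The second shows that the choice of base field matters.

First example: let $d\ge2$, and let $X$ be fibred over a smooth projective curve, with connected fibres. Suppose that the components of one fibre form a family $Z$ as in Section \ref{setup}, with a nonzero cycle $n$. This is the case if the dual complex is a sphere or a torus of dimension $d-1$, as for maximal degenerations of Calabi--Yau or abelian varieties. Every unit on the complement of finitely many fibres comes from the base curve, so $\rho$ kills all symbols in such units. Nevertheless Theorem \ref{geometric} gives an element of $\KM_d(k(X))\otimes\Q$ whose residues are exactly $[n]$. The generic fibre can be any variety over a one-variable function field which admits such a model; no modular parametrization is involved.

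Second example: replace $k$ by an algebraically closed field over which some elliptic curve $E$ has a point $Q$ of infinite order, and use valuations trivial on $k$. Let $X=E\times(\mathbb P^1)^{d-1}$. Let $Z$ consist of the fibres over $0$ and $Q$ in $E$, and of the divisors $x_i=0$ and $x_i=\infty$. The dual complex is a $(d-1)$-sphere; let $n$ be its fundamental cycle. Suppose that $\rho(\alpha)=[n]$. Taking tame symbols of $\alpha$ along $x_1=0,\dots,x_{d-1}=0$ in turn, we would obtain an element of $k(E)^\times\otimes\Q$ with divisor $\pm((Q)-(0))$, which is impossible. So Theorem \ref{geometric} fails over such a field in every dimension.

\end{document}
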